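\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\title{On the rate of blowup of critical Lorentz and Besov norms
for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be a blowup time for the Navier-Stokes system in $\R^3$, in
$\R^3_+$, or in a smooth bounded domain, and let $q<\infty$. We show that
the times at which the $L^{3,q}$ norm of the velocity is at most $M$ occupy
at most $\exp(M^C)$ dyadic scales of $T-t$. Thus the norm tends to infinity,
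and at most scales it exceeds a power of $\log\log\frac1{T-t}$. In $\R^3$
the same holds for $\dot B^{-1+3/s}_{s,q}$ with $3<s<\infty$. We also prove
that the norm is unbounded in the limiting case $\dot B^{-1}_{\infty,q}$.
\end{abstract}

\section{Introduction}

We study a velocity field $v$ and a pressure $p$ which solve
\begin{equation}\label{NS}
\partial_tv+v\cdot\nabla v-\Delta v=-\nabla p,\qquad \Div v=0
\end{equation}
in $\Omega\times]0,\infty[$, subject to
\begin{equation}\label{data}
v|_{\partial\Omega}=0,\qquad v(\cdot,0)=v_0\in C_0^\infty(\Omega),
\qquad \Div v_0=0.
\end{equation}
Throughout, $\Omega$ is $\R^3$, the half-space $\R^3_+$, or a bounded domain
with smooth boundary. Global weak solutions obeying the energy inequality go
back to Leray \cite{Le} and Hopf \cite{Ho}.

\begin{definition}
A weak Leray-Hopf solution $v$ is strong on $[t_0,t_1]$ if
$\nabla v\in L_\infty(t_0,t_1;L_2(\Omega))$. A number $0<T<\infty$ is a blowup
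time if $v$ is strong on $[0,t_1]$ for all $t_1<T$, but not on $[0,T]$.
\end{definition}

Strong solutions are unique among Leray-Hopf solutions and smooth after the
initial moment. At a blowup time,
$\|v(\cdot,t)\|_{L_\infty(\Omega)}\to\infty$ as $t\uparrow T$.

Let us review what is known about scale invariant norms near $T$. For
$\Omega=\R^3$, Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved that the
$L_3$ norm is unbounded. This was extended to $L^{3,q}$, $q<\infty$, in
\cite{Ph}, and to $\dot B^{-1+3/s}_{s,q}$, $3<s,q<\infty$, in \cite{GKP}.
The stronger property
\begin{equation}\label{lim}
\lim_{t\uparrow T}\|v(\cdot,t)\|_X=\infty
\end{equation}
was established for $X=L_3$ in the whole space \cite{Se}, in the half-space
\cite{BS1}, and near curved boundaries \cite{AB2}. Barker and Seregin
\cite{BS2}, whose paper is our starting point, proved \eqref{lim} for
$X=L^{3,q}(\R^3)$ and $X=L^{3,q}(\R^3_+)$ with $3\le q<\infty$. For the above
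Besov spaces, \eqref{lim} is due to Albritton \cite{Al}, see also
\cite{Ba1,AB1}. None of these results gives a rate.

The first rate was found by Tao \cite{Ta}: for some $\gamma>0$,
\begin{equation}\label{tao}
\limsup_{t\uparrow T}
\frac{\|v(\cdot,t)\|_{L_3(\R^3)}}{(\log\log\log\frac1{T-t})^\gamma}=\infty .
\end{equation}
There are now local, Lorentz and Besov variants of \eqref{tao}, each with at
least three logarithms, see \cite{Ba2,BPo,FHW,HNNZ}. Two logarithms are known
to suffice under axial symmetry, or for certain norms weighted by the distance
to an axis \cite{Pa,OP}. Barker and Prange \cite{BP} quantified \eqref{lim}
for $L_3(\R^3)$. They bound the number of well separated times at which the
norm is at most $M$ by a triple exponential of a power of $M$. They also show
that a bound $M$ in $L_\infty(0,T;L^{3,\infty}(\R^3))$ forces
$\int|v|^3dx\ge\exp(-\exp(M^C))\log\frac1{T-t}$, even locally near a singular
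point. We are not aware of any rate that covers singularities on a boundary.

We improve the theorem of \cite{BS2} to a quantitative statement which also
removes one logarithm from \eqref{tao}. For $1\le q\le\infty$, let $X_q$
stand for one of the two scales
$$
X_q=L^{3,q}(\Omega),\qquad\text{or}\qquad
X_q=\dot B^{-1+3/s}_{s,q}(\R^3)\quad(\Omega=\R^3,\ 3<s<\infty).
$$
Given $T$, put $I_j=[T-4^{-j},T-4^{-j-1}[$ for $j=0,1,2,\dots$.

\begin{theorem}\label{main}
Let $1\le q<\infty$. There is a constant $C$, depending only on $\Omega$ and
on the space $X_q$, such that the following holds for every $M\ge2$.

{\rm (i)} If $T$ is a blowup time, then the set
$\{t\in[0,T[\,:\|v(\cdot,t)\|_{X_q}\le M\}$ meets at most $\exp(M^C)$ of the
intervals $I_j$. Consequently, for $0<\gamma<1/C$,
\begin{equation}\label{loglog}
\lim_{t\uparrow T}\|v(\cdot,t)\|_{X_q}=\infty,\qquad
\limsup_{t\uparrow T}
\frac{\|v(\cdot,t)\|_{X_q}}{(\log\log\frac1{T-t})^{\gamma}}=\infty .
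\end{equation}

{\rm (ii)} If $v$ is strong on $[0,t]$, $0<t\le1$, and
$\|v(\cdot,t')\|_{X_q}\le M$ for all $t'\le t$, then
$$\|v(\cdot,t)\|_{L_\infty(\Omega)}\le\exp\exp(M^C)\,t^{-1/2}.$$

{\rm (iii)} If $T$ is a blowup time and $\|v(\cdot,t)\|_{X_\infty}\le M$ for
all $t<T$, then for all $t$ sufficiently close to $T$
$$\|v(\cdot,t)\|_{X_q}\ge\exp(-M^C)\Big(\log\frac1{T-t}\Big)^{1/q}.$$
\end{theorem}

Our second result concerns $s=\infty$. Here blowup limits need not decay at
spatial infinity, so the argument of \cite{ESS} is not available. The closest
result known to us is that of Wang and Zhang \cite{WZ}. They obtain regularity
if $v\in L_\infty(0,T;BMO^{-1})$, $v(\cdot,T)\in VMO^{-1}$, and in addition one
component of $v$ is bounded in $\dot B^{-1+3/s}_{s,q}$ with $3<s,q<\infty$.
The next theorem shows, in particular, that the last condition is not needed.

\begin{theorem}\label{endpoint}
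Let $\Omega=\R^3$, $1\le q<\infty$, and let $T$ be a blowup time. Then
\begin{equation}\label{endlimsup}
\limsup_{t\uparrow T}\|v(\cdot,t)\|_{\dot B^{-1}_{\infty,q}}=\infty .
\end{equation}
More precisely, if $v\in L_\infty(0,T;\dot B^{-1}_{\infty,\infty})$, then
\begin{equation}\label{endrate}
\liminf_{t\uparrow T}\Big(\log\frac1{T-t}\Big)^{-1/q}
\|v(\cdot,t)\|_{\dot B^{-1}_{\infty,q}}>0,
\end{equation}
and $v(\cdot,T)$ is not in the closure of $C_0^\infty$ in
$\dot B^{-1}_{\infty,\infty}$.
\end{theorem}

We recall the norms involved. If $f^*$ is the decreasing rearrangement of
$|f|$ and $\dot\Delta_k$ are the Littlewood-Paley projections, then
$$
\|f\|_{L^{3,q}}=\big\|\xi^{1/3}f^*(\xi)\big\|_{L_q(\R_+,d\xi/\xi)},\qquad
\|f\|_{\dot B^{\alpha}_{s,q}}
=\big\|\big(2^{k\alpha}\|\dot\Delta_kf\|_{L_s}\big)_{k\in\mathbb Z}\big\|_{\ell_q}.
$$
A singular solution with $|v|\le c/(|x|+\sqrt{T-t})$ would be bounded in
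$L^{3,\infty}$, and its $L^{3,q}$ norm would be $O((\log\frac1{T-t})^{1/q})$.
If one exists, then neither the restriction $q<\infty$ nor the exponent $1/q$
in our theorems can be improved. According to \cite[Section 1.3]{LR}, Alp\"oge
and Buckmaster have announced an unforced Type I blowup with a discretely
self-similar profile; we make no use of this. We do not know whether a single
logarithm can be reached in \eqref{loglog} without a bound in a weak norm, or
whether the upper limit in \eqref{endlimsup} is a limit.

Let us describe the proofs and their origins. The combination of backward
uniqueness and unique continuation for the vorticity comes from \cite{ESS}.
Its quantitative use, with epochs of regularity and a summation over scales at
the final time, comes from \cite{Ta} and, for information given on time
slices, from \cite{BP}. As in \cite{BS2}, we split the data following
Calder\'on \cite{Ca}. After rescaling, this shows that the solution is regular
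outside $M^c$ unit balls.

In \cite{Ta,BP} one next looks for a very wide annulus that avoids the
irregular region. Its radius may be as large as $\exp(M^c)$, and this is the
exponential that we save. We prove a backward uniqueness estimate in a
\emph{ball} of radius $R$, which gives exponential smallness in $R$ up to unit
distance from its boundary. We slide a ball of polynomial radius until it
touches one of the bad balls, and show that the latter becomes regular after a
very short time. The bad balls are removed in this way one at a time. All
Carleman estimates are interior ones, so the lack of a boundary condition for
the vorticity causes no trouble.

For Theorem \ref{endpoint} we let the ball expand in time. Under a Type I
bound, a regular ball of radius $R$ grows by a factor $1+c^{-1}/\log R$ while
the time interval shrinks by a fixed factor. Since the harmonic series
diverges, the ball eventually contains the singular point.

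\section{Proof of Theorem \ref{main}}

We write $B(x,r)$ for open balls, $B(r)=B(0,r)$, and
$Q(z,r)=B(x,r)\times]t-r^2,t[$ for $z=(x,t)$. Further, $\|\cdot\|_l$ is the
norm of $L_l(\Omega)$, $L_{l,n}$ is the space of functions that are $L_n$ in
time with values in $L_l(\Omega)$, $\mathbb P$ is the Helmholtz projection,
and $d(x)=\dist(x,\R^3\setminus\Omega)$, with $d\equiv\infty$ for
$\Omega=\R^3$. The vorticity of a solution $u$ is $\omega=\curl u$. The letter
$c$ denotes large constants which depend at most on $\Omega$ and on the
indices of the spaces. For $M\ge2$, constant factors are absorbed in $M^c$.

There is $r_\Omega>0$, with $r_\Omega=\infty$ for $\R^3$ and $\R^3_+$, such
that for every finite $r\le r_\Omega$:
\begin{itemize}
\item[(G1)] the set $\{d\ge r\}$ is nonempty and connected;
\item[(G2)] if $0<d(x)\le r$, there is $y$ with $d(y)=r$ and $|x-y|=r-d(x)$;
\item[(G3)] $|B(x,r)\cap\{0<d\le\rho\}|\le cr^2\rho$ for all $x$ and $\rho>0$.
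\end{itemize}

We use the following known facts. Their constants do not change when $\Omega$
is dilated.

\medskip
(F1) \emph{Linear theory} \cite{Gi,GS,Uk}. For $1<l\le m<\infty$ and $k=0,1$,
the Stokes semigroup satisfies
$\|\nabla^kS(t)\mathbb Pf\|_m\le
ct^{-\frac k2-\frac32(\frac1l-\frac1m)}\|f\|_l$.
For $1<l,n<\infty$, the pressure in the Stokes problem with force $f$ and zero
initial and boundary data satisfies
$\|\nabla p\|_{L_{l,n}}\le c\|f\|_{L_{l,n}}$.

\medskip
(F2) \emph{Local theory} \cite{Ka,Gi}. Let $3<m<\infty$, and let
$u_0=\mathbb Pu_0\in L_2$ with $\|u_0\|_m\le K$. Up to the time
$\tau=c^{-1}K^{-2m/(m-3)}$, the Leray-Hopf solution with data $u_0$ is unique,
is strong away from $t=0$, and satisfies
$$\|u(t)\|_m+t^{1/2}\|\nabla u(t)\|_m+t^{3/(2m)}\|u(t)\|_\infty\le cK.$$

(F3) \emph{Interior regularity.} Let $u,p$ be a suitable weak solution in
$Q(z,r)$. Then $|\nabla^ku|\le c_kr^{-k-1}$ in $Q(z,r/2)$ for all $k\ge0$,
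provided that either $|u|\le1/r$ in $Q(z,r)$ (\cite{Sr} and
\cite[Appendix]{CSTY}), or $r^{-2}\int_{Q(z,r)}(|u|^3+|p|^{3/2})\le\eps_*$ with
an absolute constant $\eps_*$ (\cite{CKN,ESS}). Also, see for example
\cite{SZ}, for $\rho\le r$
\begin{equation}\label{pdecay}
\int_{Q(z,\rho)}|p|^{3/2}\le c\Big(\frac\rho r\Big)^3\int_{Q(z,r)}|p|^{3/2}
+c\int_{Q(z,r)}|u|^3 .
\end{equation}

(F4) \emph{Recovery of the velocity.} If $u\in W^1_m(\Omega)$, $m>3$, is
divergence free and vanishes on $\partial\Omega$, then for $x\in\Omega$ and
$L>0$
\begin{equation}\label{green}
|u(x)|\le c\int_{B(x,L)\cap\Omega}\frac{|\omega(y)|}{|x-y|^2}\,dy
+cL^{-3/m}\|u\|_m .
\end{equation}
Indeed, the Dirichlet Green function of the Laplacian obeys
$|\nabla_y^k\Gamma(x,y)|\le c|x-y|^{-1-k}$ for $k=0,1$, see \cite{GW}. Take a
standard cut-off $\chi\in C_0^\infty(B(x,L))$ equal to $1$ in $B(x,L/2)$,
multiply
$-\Delta(\chi u)=\chi\curl\omega-2\partial_i(u\,\partial_i\chi)+u\Delta\chi$
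by $\Gamma$, and integrate by parts.

\medskip
The size of a field $f\in L_2(\Omega)$, extended by zero, at the scale $r$ will
be measured by
$$
[f]_r=\sup\Big\{r^{-2}\Big|\int f(x)\cdot\varphi\Big(\frac{x-y}r\Big)dx\Big|:\
y\in\R^3,\ \varphi\in C_0^\infty(B(1)),\ \|\varphi\|_{C^2}\le1\Big\}.
$$
Clearly $[f]_r=[rf(r\,\cdot)]_1$, and
\begin{equation}\label{compare}
[f]_r\le(r'/r)^4[f]_{r'}\qquad\text{for }r\le r'.
\end{equation}
Moreover, for $1\le q\le\infty$,
\begin{equation}\label{sum}
\big\|([f]_{2^{-j}})_{j\in\mathbb Z}\big\|_{\ell_q}
\le c\min\big\{\|f\|_{X_q},\|f\|_{\dot B^{-1}_{\infty,q}}\big\}.
\end{equation}
For Lorentz spaces this follows from $[f]_r\le r^{-2}\int_0^{|B(r)|}f^*$ and
Hardy's inequality. For Besov spaces it follows from
$[f]_{2^{-j}}\le c\sum_k2^{-|j-k|}2^{-k}\|\dot\Delta_kf\|_\infty$ and the
inequalities of Young and Bernstein.

We need four lemmas. The first is a Calder\'on splitting, as in \cite{BS2} for
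Lorentz spaces and \cite{Al,AB1,Ba1} for Besov spaces. We take the subcritical
part small, so that all bounds are polynomial.

\begin{lemma}\label{split}
There is $m\ge6$, depending only on $X_\infty$, with the following property.
Let $u,p$ be a strong solution on $[0,1]$ in a dilate of $\Omega$, with
$\|u(0)\|_{X_\infty}\le M$ and $M\ge2$. Then $u=a+w$, where
\begin{equation}\label{ap1}
\int_{1/4}^1\big(\|a\|_m^m+\|w\|_{10/3}^{10/3}+\|u\|_m\big)dt\le M^c .
\end{equation}
For every unit ball $B$ in the domain, with $(p)_B$ the mean of $p$ over $B$,
\begin{equation}\label{ap2}
\int_{1/4}^1\int_B\big(|u|^{10/3}+|p-(p)_B|^{3/2}\big)dx\,dt\le M^c .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta>0$ be such that $\eta M$ is a small constant. We first write
$u(0)=a_0+w_0$, where $\|w_0\|_2\le M^c$ and $a_0$ generates a Leray-Hopf
solution $a$ of the Navier-Stokes system with
\begin{equation}\label{abound}
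\int_0^1\|a\|_\infty^2dt+\sup_{1/8\le t\le1}
\big(\|a\|_m+\|\nabla a\|_m+\|a\|_\infty\big)\le c .
\end{equation}
In the Lorentz case take $m=6$ and
$a_0=\mathbb P(u(0)\mathbf 1_{|u(0)|\le\eta})$. Integrating the distribution
function gives $\|a_0\|_6^6\le c\eta^3M^3$ and $\|w_0\|_2^2\le cM^3/\eta$, and
(F2) gives \eqref{abound}.

In the Besov case take $m=2s$. Let $u(0)=\sum_{j\ge0}u_j$ be the inhomogeneous
Littlewood-Paley decomposition, so that $\|u_j\|_s\le cM2^{j(1-3/s)}$. Let
$g_j$ be the part of $u_j$ where $|u_j|>\eta2^{j(1-1/s)}$. Then
$$
\|g_j\|_2^2\le c\eta^{2-s}M^s2^{-2j/s},\qquad
\|u_j-g_j\|_m\le c(\eta M)^{1/2}2^{j(1-2/s)} .
$$
Put $w_0=\mathbb P\sum_j\widetilde\Delta_jg_j$, where $\widetilde\Delta_j$ are
enlarged projections with $\widetilde\Delta_ju_j=u_j$. Then $\|w_0\|_2\le M^c$.
For $a_0=u(0)-w_0$, the function $e^{t\Delta}a_0$ has size at most
$c(\eta M)^{1/2}$ in the norm
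$$\sup_{0<t\le1}\big(t^{\frac12-\frac1s}\|a(t)\|_m
+t^{\frac12-\frac1{4s}}\|a(t)\|_\infty\big).$$
Since $\|e^{t\Delta}\mathbb P\Div F\|_l\le ct^{-1/2}\|F\|_l$ for $l=2,m,\infty$,
the Picard iteration converges to a solution $a$ which is small in this norm
and bounded in $L_2$. As $a\otimes a\in L_{2,2}$, it is a Leray-Hopf solution.
Applying (F2) from the time $1/16$, we get \eqref{abound}.

In both cases $w=u-a$ satisfies
$\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\|a\|_\infty^2\|w\|_2^2$. Hence the
norms of $w$ in $L_{2,\infty}$ and $L_{10/3,10/3}$, and of $\nabla w$ in
$L_{2,2}$, are at most $M^c$.

Let $\zeta(t)$ be smooth, equal to $0$ for $t\le1/8$ and to $1$ for $t\ge1/4$.
The pair $\zeta u,\zeta p$ solves the Stokes problem with zero data and force
$f_1+f_2+f_3$, where
$$
f_1=-\zeta w\cdot\nabla w,\quad
f_2=\zeta'w-\zeta(a\cdot\nabla w+w\cdot\nabla a),\quad
f_3=\zeta'a-\zeta a\cdot\nabla a .
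$$
Each $f_i$ belongs to $L_{2,2}$, because $u$ and $a$ are strong on $[1/8,1]$,
so the solution splits accordingly. By the H\"older and Sobolev inequalities,
$$
\|f_1\|_{L_{9/8,3/2}}+\|f_1\|_{L_{3/2,1}}+\|f_2\|_{L_{2,2}}
+\|f_3\|_{L_{m,m}}\le M^c .
$$
The function $t^{-\frac32(\frac1l-\frac1m)}$ is integrable at zero for
$l=\frac32,2,m$. So Duhamel's formula bounds $\int_{1/4}^1\|u\|_mdt$. The
pressure bound follows from (F1) and the Poincar\'e-Sobolev inequality in $B$.
\end{proof}

We call a point $z$ \emph{$r$-quiet} for $u$ if $|\nabla^ku(z)|\le r^{-k-1}$
for $0\le k\le3$, and \emph{quiet} if it is $1$-quiet. An $r$-quiet point is
$r'$-quiet for all $r'\le r$. At an $r$-quiet point, the vorticity equation
gives
\begin{equation}\label{vort}
|\partial_t\omega-\Delta\omega|\le r^{-1}|\nabla\omega|+r^{-2}|\omega|,
\qquad |\partial_t\omega|\le cr^{-4}.
\end{equation}

\begin{lemma}\label{quiet}
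There is an absolute constant $c_1$ such that the following holds. Let $K\ge2$,
$1/K\le r\le1$, and let $u,p$ be a smooth solution of \eqref{NS} in the closure
of $Q(z_0,r)$. If
$$\int_{Q(z_0,r)}|p|^{3/2}\le K,\qquad\int_{Q(z_0,r)}|u|^3\le K^{-c_1},$$
then $z_0=(x_0,t_0)$ is quiet.
\end{lemma}

\begin{proof}
By \eqref{pdecay},
$\rho^{-2}\int_{Q(z_0,\rho)}(|u|^3+|p|^{3/2})\le c\rho K^4+c\rho^{-2}K^{-c_1}$.
This is at most $\eps_*$ if $\rho$ is a small multiple of $K^{-4}$ and $c_1$ is
large. By (F3), $|\nabla^ku|\le K^c$ in $Q(z_0,\rho/2)$ for $k\le4$.

Let $u_h$ be the spatial mollification of $u$ at a scale $h\le\rho/2$, and put
$F(t)=\nabla^ku_h(x_0,t)$ with $k\le3$. On $]t_0-\rho^2/4,t_0[$ we have
$\|F\|_{L_3}\le h^{-c}K^{-c_1/3}$ and, by \eqref{NS},
$\|F'\|_{L_{3/2}}\le(K/h)^c$. Thus, for $0<\tau\le\rho^2/4$,
$$
|\nabla^ku(z_0)|\le K^ch+\tau^{1/3}(K/h)^c+\tau^{-1/3}h^{-c}K^{-c_1/3},
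$$
with $c$ independent of $c_1$. Choose first $h$ and then $\tau$ as negative
powers of $K$, and finally $c_1$, so that each term is at most $1/3$.
\end{proof}

The next two lemmas are linear. They rest on a standard commutator identity.
Let $P=\partial_t+\Delta$, let $F$ have compact support in space-time, and put
$V=e^\phi F$, where $\phi$ is smooth near that support. Then
$e^\phi PF=\mathcal SV+\mathcal AV$ with
$$
\mathcal S=\Delta+U,\qquad U=|\nabla\phi|^2-\phi_t,\qquad
\mathcal A=\partial_t-2\nabla\phi\cdot\nabla-\Delta\phi .
$$
Dropping $\int|\mathcal AV|^2$ and integrating by parts in
$2\int\mathcal SV\cdot\mathcal AV$, we find
\begin{equation}\label{comm}
\int e^{2\phi}|PF|^2\ge\int\big(|\mathcal SV|^2
+4\phi_{ij}\,\partial_iV\cdot\partial_jV+W|V|^2\big),
\end{equation}
$$
W=4\phi_{ij}\phi_i\phi_j-4\nabla\phi\cdot\nabla\phi_t+\phi_{tt}-\Delta^2\phi .
$$
Here integrals are over space-time and subscripts denote derivatives. For any
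smooth $\Theta$ we also have
\begin{equation}\label{grad}
\int\Theta|\nabla V|^2=\int\Big(\Theta U+\frac12\Delta\Theta\Big)|V|^2
-\int\Theta\,V\cdot\mathcal SV .
\end{equation}

The following backward uniqueness estimate is our main tool. A weight that is
a product of a function of time and a function of space occurs in the
half-space inequality of \cite{ESS}. A weight proportional to $(R^2-x^2)/t$ was
used for the one-dimensional heat equation in \cite{DE}. In this section we
need only $\beta=0$ and bounded coefficients; the general case is for
Section 3.

\begin{lemma}\label{BU}
There are absolute positive constants $\eps_0$, $c_2$, $R_0$ such that the
following holds. Let $R\ge R_0$, $0<\tau\le1$, $R^2\le\sigma\le2R^2$,
$0\le\beta\le R^2$, and
$$
\psi=\sigma-\beta t-|x|^2,\qquad G=\{0\le t\le\tau,\ \psi>0\},\qquad
b=\Big(4+\frac{\eps_0(\tau-t)R^2}{\psi\log R}\Big)^{1/2}.
$$
Suppose that a smooth vector field $f$ satisfies
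$$
|Pf|\le b|\nabla f|+b^2|f|,\qquad |f|+|\nabla f|+|\partial_tf|\le R^5
\qquad\text{in }G,
$$
and that $|f(x,0)|\le e^{-20R^2}$ whenever $\psi(x,0)\ge1$. Then
$$\int_Ge^{\eps_0(\tau-t)\psi}|f|^2dx\,dt\le R^{c_2}.$$
\end{lemma}

\begin{proof}
Put $\kappa=4000$, $\eps_0=e^{-\kappa}$, $\ell=\log R$, and
$$
g(t)=e^{-\kappa t}-e^{-\kappa\tau},\qquad\Phi=g\psi,\qquad
N=|\nabla\Phi|^2-\Phi_t .
$$
We have $\kappa\eps_0(\tau-t)\le g\le1$, $-g'\ge\kappa g$, and
$g''=-\kappa g'$. Since $-\Phi_t=|g'|\psi+\beta g$ and
$\Phi_{tt}=g''\psi+2\beta|g'|$, it follows that in $G$
\begin{equation}\label{Phi}
\Phi_{tt}\ge-\kappa\Phi_t\ge0,\quad
-\nabla\Phi\cdot\nabla\Phi_t\ge\kappa|\nabla\Phi|^2,\quad
\Phi_{ij}=-2g\delta_{ij},\quad N\ge\max\{\Phi,g^2R^2\}.
\end{equation}
For the last bound, note that $N\ge g^2(|x|^2+\psi+\beta t)=g^2\sigma$.

We work in the part of $G$ where $\Phi\ge\ell$, with the weight
$$\phi=H(\Phi),\qquad H(\xi)=\xi+\ell^{-1}\xi\log\xi .$$
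For $\ell\le\xi\le2R^2$ we have $\xi\le H\le4\xi$, $1\le H'\le4$, and
$H''=1/(\ell\xi)$. Hence $|\nabla\phi|^2\le U\le16N$ and
$(\phi_{ij})\ge-8I$. Direct calculation gives
$$
W=H''\big(2H'|\nabla\Phi|^2-\Phi_t\big)^2-8g(H')^3|\nabla\Phi|^2
-4(H')^2\nabla\Phi\cdot\nabla\Phi_t+H'\Phi_{tt}-\Delta^2\phi,
$$
$$
\Delta^2\phi=H''''|\nabla\Phi|^4-20gH'''|\nabla\Phi|^2+60g^2H''
\le82\,\ell^{-2}H''N^2 .
$$
By \eqref{Phi}, for large $R$,
$$
W\ge\kappa N+\frac12H''N^2\ge\Theta N,\qquad\text{where}\quad
\Theta=\kappa+\frac12g^2R^2H''=\kappa+\frac{gR^2}{2\ell\psi}.
$$
Observe that $1000\,b^2\le\Theta\le\kappa+N\ell^{-2}\le N$, and that
$$
\Delta\Theta=(\Theta-\kappa)\Big(\frac{2|\nabla\Phi|^2}{\Phi^2}
+\frac6\psi\Big)\le\Theta N .
$$
Let $F$ be smooth with compact support in $G\cap\{\Phi\ge\ell,\ t>0\}$, and put
$Y=\int(|\mathcal SV|^2+\Theta N|V|^2)$. By \eqref{grad},
$\int\Theta|\nabla V|^2\le17Y$. So \eqref{comm} gives
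$$\int e^{2\phi}|PF|^2\ge Y-32\int|\nabla V|^2
\ge\Big(1-\frac{544}\kappa\Big)Y\ge\frac Y2 .$$
Since $e^{2\phi}|\nabla F|^2\le2|\nabla V|^2+32N|V|^2$, we arrive at
\begin{equation}\label{carl}
\int e^{2\phi}\big(\Theta|\nabla F|^2+\Theta^2|F|^2\big)\le67Y
\le134\int e^{2\phi}|PF|^2 .
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1]$ and to $1$ on
$[2,\infty[$. Put $\eps=e^{-20R^2}$ and $F=\chi(\Phi/\ell)\chi(t/\eps)f$. Where
$\Phi\ge\ell$, we have $\psi(x,0)\ge\psi\ge1$ and $b\le R$. If also
$t\le2\eps$, then $|f|\le3\eps R^5$. Therefore, on the support of $F$,
$$
|PF|\le b|\nabla F|+b^2|F|
+R^c\big(\mathbf 1_{\Phi\le2\ell}+\mathbf 1_{t\le2\eps}\big).
$$
The first two terms are absorbed in \eqref{carl}, because $b^2\le\Theta/1000$.
On $\{\Phi\le2\ell\}$ we have $e^{2\phi}\le R^{16}$. The set
$G\cap\{t\le2\eps\}$ has measure at most $cR^3\eps$, and
$e^{2\phi}\le e^{16R^2}$ on it. Hence $\int e^{2\Phi}|F|^2\le R^c$. For the same
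reasons, these two sets contribute at most $R^c$ to $\int_Ge^{2\Phi}|f|^2$, and
$F=f$ outside them. It remains to note that $2\Phi\ge\eps_0(\tau-t)\psi$.
\end{proof}

We shall check the condition at $t=0$ as follows. For large $R$ and
$R^2\le\sigma\le2R^2$,
\begin{equation}\label{final}
|\nabla^2u|\le R^3\text{ in }B(\sqrt\sigma),\quad[u]_1\le e^{-R^3}
\quad\Longrightarrow\quad
|\omega(x)|\le e^{-20R^2}\text{ for }|x|^2\le\sigma-1 .
\end{equation}
Indeed, mollification at the scale $h=e^{-21R^2}$ gives
$|\omega(x)|\le cR^3h+ch^{-6}[u]_1$.

The last lemma is classical spatial unique continuation. We include a proof in
order to track the constants.

\begin{lemma}\label{UC}
There is an absolute constant $c_3$ such that the following holds. Let $K\ge2$
and $1\le r\le K$. Suppose that, in $B(r)\times]-1/K,1/K[$, the derivatives
$\nabla^2f$ are locally bounded and
$$
|Pf|\le K(|f|+|\nabla f|),\qquad|f|+|\nabla f|+|\partial_tf|\le K .
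$$
If $\eps:=\int_{-1/K}^{1/K}\int_{B(r/10)}|f|^2\le\exp(-K^{c_3})$, then
$|f(x,0)|\le e^{-K}$ for $|x|\le r-1/K$.
\end{lemma}

\begin{proof}
Rescaling and replacing $K$ by $K^3$, we may assume that $r=1$. For
$1/20\le|x|\le1$ and $|t|\le1/K$, put
$$\phi=\lambda\Big(\frac1{|x|}-\frac1{1-1/(4K)}-80K^2t^2\Big),\qquad\lambda\ge1.$$
Then $(\phi_{ij})\ge-\lambda|x|^{-3}I$,
$W=8\lambda^3|x|^{-7}-160\lambda K^2$, and
$U\le\lambda^2|x|^{-4}+160\lambda K$. For $F$ supported in this region,
\eqref{grad} with $\Theta=6\lambda|x|^{-3}$ gives
$$
6\lambda\int|x|^{-3}|\nabla V|^2\le
\int\big(6\lambda^3|x|^{-7}+c\lambda^2K\big)|V|^2+\int|\mathcal SV|^2 .
$$
Combining this with \eqref{comm}, we find for $\lambda\ge cK^2$
$$\int e^{2\phi}\big(\lambda|\nabla F|^2+\lambda^3|F|^2\big)
\le c\int e^{2\phi}|PF|^2 .$$
Take $F=\chi f$. Here $\chi$ is a cut-off with derivatives of size $K^c$, which
is supported in $\{\frac1{20}<|x|<1,\ |t|<\frac3{4K}\}$ and equals $1$ on
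$\{\frac1{15}\le|x|\le1-\frac1{4K},\ |t|\le\frac1{2K}\}$. The terms
$K(|F|+|\nabla F|)$ are absorbed if $\lambda\ge cK^2$. Where derivatives of
$\chi$ do not vanish, either $\phi\le0$, or $|x|\le1/15$ and
$\phi\le20\lambda$. On the latter set $\int(|f|^2+|\nabla f|^2)\le K^c\eps$ by
Caccioppoli's inequality.

On $\{\frac1{15}\le|x|\le1-\frac1{2K},\ |t|\le\frac1{40K^2}\}$ we have
$\phi\ge\lambda/(8K)$. So, if $\eps\le e^{-40\lambda}$,
$$\int_{|t|\le1/(40K^2)}\int_{B(1-1/(2K))}|f|^2\le K^ce^{-\lambda/(4K)}.$$
If $|f(x,0)|>e^{-K}$ for some $|x|\le1-1/K$, the Lipschitz bound makes the left
side at least $K^{-c}e^{-6K}$. This is impossible when $\lambda$ is a large
multiple of $K^2$. Finally, choose $c_3$ so that $K^{c_3}\ge40\lambda$.
\end{proof}

We can now prove a regularity criterion which involves only two moments of
time. Criteria of this kind in $\R^3$ appear in \cite{AB1,BP}. What is new is
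the single exponential, and the presence of the boundary.

\begin{proposition}\label{key}
There is $C_1$, depending only on $\Omega$ and $X_\infty$, such that the
following holds. Let $v$ be strong on $[t_0,t_1]$, $r=\sqrt{t_1-t_0}$, $M\ge2$,
and
$$
\|v(\cdot,t_0)\|_{X_\infty}\le M,\qquad[v(\cdot,t_1)]_r\le\exp(-M^{C_1}),
\qquad r\le M^{-C_1}r_\Omega .
$$
Then $v$ is strong on $[t_0,t_1+r^2]$, and $\|v(\cdot,t_1)\|_\infty\le1/r$.
\end{proposition}

\begin{proof}
Put $u(x,t)=rv(rx,t_0+r^2t)$, and keep the notation $\Omega$, $d$, $r_\Omega$,
$p$ for the rescaled objects. Let $M_0=M$ and $M_{i+1}=M_i^{C_0}$, where $C_0$
is large compared with all the constants $c,c_1,c_2,c_3,R_0,1/\eps_0$ and $m$.
Set
$$
\delta=1/M_2,\qquad L=M_5,\qquad D=12L,\qquad\rho=1/M_6,\qquad R=M_8 .
$$
With $C_1=C_0^9$, the assumptions give $[u(\cdot,1)]_1\le e^{-R^3}$ and
$r_\Omega\ge M_9$. Lemma \ref{split} applies to $u$.

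\medskip
\emph{Step 1. There are few bad balls.} For a finite set $Z\subset\{d\ge D\}$,
let $\mathcal H(Z,t')$ be the statement
\begin{center}
every $(x,t)$ with $d(x)\ge D$, $\dist(x,Z)\ge1$ and $t'\le t\le1$ is quiet.
\end{center}
Suppose that $d(x)\ge D$ and that $(x,t)$ is not quiet for some $t\in[1/2,1]$.
By \eqref{ap2}, Lemma \ref{quiet} with radius $1/2$, and H\"older's inequality,
$$\int_{1/4}^1\int_{B(x,1/2)}\big(|a|^m+|w|^{10/3}\big)\ge M^{-c}.$$
Let $Z_0$ be a maximal family of such points $x$ with mutual distances at least
$1$. By \eqref{ap1}, it has at most $M_1$ elements. By maximality,
$\mathcal H(Z_0,1/2)$ holds.

\medskip
\emph{Step 2. Most times are good.} Call $t\in[1/2,1-2/M_4]$ \emph{good} if
\begin{equation}\label{good}
\|u(t')\|_m+\|\nabla u(t')\|_m+\|u(t')\|_\infty\le M_4
\qquad\text{for }|t'-t|\le2/M_4 .
\end{equation}
Let $\tau$ be the time given by (F2) for $K=M_3^2$. If $1/2\le t\le1-\tau$ and
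$\|u(t-\tau/2)\|_m\le K$, then $t$ is good. By \eqref{ap1}, the times in
$[1/2,1]$ that are not good therefore have measure at most
$\tau+M^c/K\le1/M_3$. If $t$ is good, then (F3) gives
\begin{equation}\label{goodint}
|\nabla^ku(x,t')|\le M_6^c\qquad
\text{for }k\le3,\quad d(x)\ge\rho,\quad|t'-t|\le1/M_4 .
\end{equation}

\emph{Step 3. Smallness of the vorticity near a quiet ball.} Let $t$ be good,
let $B(y,R)\subset\Omega$, and suppose that all points of
$B(y,R)\times[t-2\delta,1]$ are quiet. Let $L'\in\{L,2L\}$ and $x_1$ be such that
$B(x_1,L')\subset B(y,R-1)$ and $d(x_1)\ge10L'$. We claim that
\begin{equation}\label{small}
|\omega(\cdot,t)|\le e^{-M_7}\qquad\text{in }B(x_1,10L'-2\rho).
\end{equation}
By \eqref{vort} and \eqref{final}, Lemma \ref{BU} applies to
$f(x,t')=\omega(y+x,1-t')$ with $\sigma=R^2$, $\beta=0$ and
$\tau=1-t+2\delta$. Since $\psi\ge R$ for $|x|\le R-1$, it gives
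$$
\int_{t-\delta}^1\int_{B(y,R-1)}|\omega|^2\le R^{c_2}e^{-\eps_0\delta R}
\le\exp(-M_7^{c_3}).
$$
By \eqref{goodint}, Lemma \ref{UC} then applies to
$f(x,t')=\omega(x_1+x,t-t')$, with $K=M_7$ and radius $10L'-\rho$. This proves
\eqref{small}.

\medskip
\emph{Step 4. Removal of one bad ball.} Suppose that $\mathcal H(Z,t')$ holds,
where $\emptyset\ne Z\subset Z_0$ and $1/2\le t'\le5/8$. We show that
$\mathcal H(Z\setminus\{x_*\},t'+3\delta)$ holds for some $x_*\in Z$.

By (G1), the set $\{d\ge D+R\}$ is connected and contains a ball of radius
$M_9/2$. Comparing volumes, we see that it contains a point at distance greater
than $R+1$ from $Z$. By (G2), it also contains a point at distance at most $R$
from $Z$. Hence there are $y$ and $x_*\in Z$ with
$$d(y)\ge D+R,\qquad\dist(y,Z)=|y-x_*|=R+1 .$$
All points of $B(y,R)\times[t',1]$ are quiet.

Let $x_1$ be the point of the segment $[x_*,y]$ at distance $2L$ from $x_*$.
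Then $B(x_1,L)\subset B(y,R-1)$ and $d(x_1)\ge10L$. For every good
$t\ge t'+2\delta$, Step 3 gives $|\omega(\cdot,t)|\le e^{-M_7}$ in
$B(x_*,L+2)$. By \eqref{green} and \eqref{good},
$$|u(\cdot,t)|\le cLe^{-M_7}+cL^{-3/m}M_4\le1/M_4\qquad\text{in }B(x_*,2).$$
For the remaining times we use Step 2, \eqref{ap2} and H\"older's inequality.
Altogether,
$$
\int_{t'+2\delta}^1\int_{B(x_*,2)}|u|^3\le cM_4^{-3}+M^cM_3^{-1/10}
\le M_2^{-c_1}.
$$
Lemma \ref{quiet}, with $K=M_2$ and radius $\sqrt\delta$, now shows that all
points of $B(x_*,1)\times[t'+3\delta,1]$ are quiet, as required.

\medskip
\emph{Step 5. Conclusion.} Since $3\delta M_1\le1/8$, repeated use of Step 4
yields $\mathcal H(\emptyset,5/8)$. Fix a good time $t\in[3/4,7/8]$, and let
$d(x)>2\rho$. By (G2), there are $x_1$ and $y$ with
$$
d(x_1)\ge20L,\quad|x-x_1|<20L-2\rho,\qquad d(y)\ge D+R,\quad|x_1-y|\le R-8L .
$$
Step 3 with $L'=2L$ gives $|\omega(x,t)|\le e^{-M_7}$. In the layer
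$\{0<d\le2\rho\}$ we use \eqref{good}, (G3), and the elementary inequality
$\int_E|\omega(y)||x-y|^{-2}dy\le c|E|^{\frac13-\frac1m}\|\omega\|_m$. Then
\eqref{green} gives
$$
\|u(t)\|_\infty\le cLe^{-M_7}+cM_4(L^2\rho)^{\frac13-\frac1m}+cM_4L^{-3/m}
\le M_4^{-2}.
$$
Interpolating with \eqref{good}, we get $\|u(t)\|_{2m}\le M_4^{-1/2}$. By (F2)
with exponent $2m$, the solution is strong up to the time $t+2$, and
$\|u(1)\|_\infty\le cM_4^{-1/2}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a blowup time and let $t\in I_k$, $t\ge0$. Let $n$ be the number of
indices $j\le k-2$ such that $I_j$ contains a time $t_j\ge0$ with
$\|v(\cdot,t_j)\|_{X_\infty}\le M$. All but $c\log M$ of them satisfy
$2^{-j}\le M^{-C_1}r_\Omega$. For such $j$, the number $r=\sqrt{t-t_j}$
satisfies $2^{-j-2}\le r\le2^{-j}$ and $t+r^2>T$. So the conclusion of
Proposition \ref{key} fails for the interval $[t_j,t]$, and therefore
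$[v(\cdot,t)]_r>\exp(-M^{C_1})$. By \eqref{compare} and \eqref{sum},
\begin{equation}\label{count}
n\le c\log M+c\exp(qM^{C_1})\,\|v(\cdot,t)\|_{X_q}^q .
\end{equation}

Under the assumption of (iii), $n\ge c^{-1}\log\frac1{T-t}$ for $t$ close to
$T$. Thus \eqref{count} proves (iii).

For (i), take any finite family of intervals $I_j$ meeting the set in question,
and choose $t$ in this set and in the last interval of the family. Since
$\|\cdot\|_{X_\infty}\le c\|\cdot\|_{X_q}$, inequality \eqref{count}, with $cM$
in place of $M$, bounds the size of the family by $\exp(M^C)$. The first part
of \eqref{loglog} follows at once. For large $J$, take $M=(\log J)^{1/C}$. On
one of the $J+1$ intervals $I_J,\dots,I_{2J}$ the norm exceeds $M$, while
$\log\log\frac1{T-t}\le2\log J$ there. This gives the second part.

For (ii), consider in decreasing order the dyadic numbers
$r\le\min\{\sqrt t,(cM)^{-C_1}r_\Omega\}$. By \eqref{sum}, one of the first
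$\exp(M^c)$ of them satisfies $[v(\cdot,t)]_r\le\exp(-(cM)^{C_1})$. Proposition
\ref{key} on $[t-r^2,t]$ gives
$\|v(\cdot,t)\|_\infty\le1/r\le\exp\exp(M^C)\,t^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{endpoint}}

In this section $\Omega=\R^3$. For $z=(x,t)$ we introduce the scale invariant
quantity
$$
\mathcal E(z,r)=\sup_{t-r^2<t'<t}\frac1r\int_{B(x,r)}|u(\cdot,t')|^2
+\frac1r\int_{Q(z,r)}|\nabla u|^2
+\frac1{r^2}\int_{Q(z,r)}\big(|u|^3+|p|^{3/2}\big).
$$
For $M\ge2$, let $\mathcal T(M,A)$ be the class of smooth finite energy
solutions $u,p$ of \eqref{NS} in $\R^3\times[-A^2,0]$ such that
$\mathcal E(z,r)\le M$ whenever $Q(z,r)$ lies in this slab. In this class,
smallness of the vorticity produces quiet points nearby.

\begin{lemma}\label{local}
For every $M$ there is $\eta=\eta(M)\in]0,1[$ with the following property. If
$u\in\mathcal T(M,1/\eta)$ and $\int_{-1}^0\int_{B(x_1,1)}|\omega|^2\le\eta$ for
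some $|x_1|\le4$, then the point $(0,0)$ is quiet.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u^{(n)}$, $x_1^{(n)}$ with $\eta=1/n$. By
the usual compactness of suitable weak solutions, see \cite{ESS}, we may assume
that $x_1^{(n)}\to x_1$ and that $u^{(n)}\to u$ in $L_3(Q(0,A))$ for every $A$,
where $u$ is a suitable weak solution. Its vorticity vanishes in
$B(x_1,1)\times]-1,0[$, and $\int_{B(A)}|u(\cdot,t)|^2\le MA$ for all $A\ge1$
and almost all $t\in]-1,0[$.

By \cite{CKN}, for almost every $t\in]-1,0[$ there are no singular points in
$\R^3\times\{t\}$. For such $t$ and any $A$, the field $u$ and its spatial
derivatives are bounded in $B(x_1,A)$ for times near $t$, by (F3). Apply Lemma
\ref{UC} at these times, with $K\to\infty$ and with radii $10,100,\dots$ in
turn. It follows that $\omega(\cdot,t)\equiv0$. So $u(\cdot,t)$ is harmonic, and
the growth bound forces it to vanish. Thus $\int_{Q(0,1)}|u^{(n)}|^3\to0$. By
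Lemma \ref{quiet}, the origin is quiet for $u^{(n)}$ with $n$ large, a
contradiction.
\end{proof}

\begin{lemma}\label{grow}
There is an absolute constant $\Lambda$, and for every $M$ a number $R_1(M)$,
such that the following holds. Let $R\ge R_1(M)$, $u\in\mathcal T(M,R)$ and
$[u(\cdot,0)]_1\le e^{-R^3}$. If all points of $B(R)\times[-1,0]$ are quiet,
then all points of $B(R')\times[-1/16,0]$ are $\frac14$-quiet, where
$$R'=R\Big(1+\frac1{8\Lambda\log R}\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Put $\Lambda=4(c_2+2)/\eps_0$, $K=\Lambda\log R$ and $\beta=R^2/K$. For integers
$n\ge0$ with $nK\le\beta/2$, let
$$
\psi_n=R^2+nK-\beta t-|x|^2,\qquad G_n=\{0\le t\le1,\ \psi_n>0\}.
$$
At each point of $G_n$, either $|x|<R$ or $t<1/2$. For $\xi>0$ define
$$r(\xi)=\min\big\{1/2,\ \sqrt{(\xi+K)/\beta}\big\}.$$
For large $R$ we have $r(\xi)\ge K/R\ge1/R$. We prove by induction that
\begin{equation}\label{front}
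(x,-t)\ \text{ is }\ r(\psi_n(x,t))\text{-quiet for all }(x,t)\in G_n .
\end{equation}
At points with $|x|<R$ this is true by assumption. In particular, it is true
for $n=0$.

Assume \eqref{front} for some $n$ with $(n+1)K\le\beta/2$. We apply Lemma
\ref{BU} in $G_n$ to $f(x,t)=\omega(x,-t)$, with $\tau=1$. The points with
$t\ge1/2$ are quiet. For $t<1/2$ we have
$r(\psi_n)^{-2}\le4+\beta/\psi_n\le b^2$, since $\Lambda\ge2/\eps_0$. So the
assumptions of that lemma follow from \eqref{vort}, \eqref{final} and the bound
$r(\xi)\ge1/R$. We obtain
\begin{equation}\label{behind}
\int_{\{0\le t\le3/4,\ \psi_n\ge K\}}|f|^2\le R^{c_2}e^{-\eps_0K/4}=R^{-2}.
\end{equation}

Now let $(x,t)\in G_{n+1}$ with $|x|\ge R$, so that $t<1/2$. Put
$\xi=\psi_{n+1}(x,t)$, $r=r(\xi)$ and $x_1=x-4rx/|x|$. For $y\in B(x_1,r)$ we
have $|y|\le|x|-3r$, and hence $|y|^2\le|x|^2-3rR\le|x|^2-3K$. If in addition
$t\le t'\le t+r^2$, then $t'\le3/4$ and
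$$\psi_n(y,t')\ge(\xi-K)+3K-\beta r^2\ge K .$$
Thus \eqref{behind} gives
$$\frac1r\int_t^{t+r^2}\int_{B(x_1,r)}|f|^2\le\frac1R\le\eta(M).$$
The solution $ru(x+r\,\cdot,-t+r^2\,\cdot)$ belongs to $\mathcal T(M,1/\eta)$.
By Lemma \ref{local}, the point $(x,-t)$ is $r$-quiet for $u$. This completes
the induction.

For the last admissible $n$ we have $(n+1)K>\beta/2$. If
$|x|^2<R^2+\beta/8=R'^2$ and $0\le t\le1/16$, then $\psi_n+K>5\beta/16$. For
large $R$, this implies $\psi_n>0$ and $r(\psi_n)=1/2$. The lemma follows from
\eqref{front}.
\end{proof}

\begin{proposition}\label{typeI}
For every $M$ there are positive $\eps$ and $\rho$ such that
$u\in\mathcal T(M,1)$ and $[u(\cdot,0)]_1\le\eps$ imply $|u(0,0)|\le1/\rho$.
\end{proposition}

\begin{proof}
For small $h$, the ball $B(1)$ contains at least $c^{-1}h^{-3}$ disjoint balls
of radius $2h$. One of them, say $B(y,2h)$, satisfies
$$\frac1h\int_{-1}^0\int_{B(y,2h)}|\omega|^2\le cMh^2 .$$
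Fix $h=h(M)\le\eta/2$ such that $cMh^2\le\eta$. By Lemma \ref{local}, rescaled,
all points of $B(y,h)\times[-h^2,0]$ are $h$-quiet.

Define sequences, depending only on $M$, by $r_0=h$ and
$$
\rho_j=\frac{4^{-j}h}{R_1(M)},\qquad\widehat R_j=\frac{r_j}{\rho_j},\qquad
r_{j+1}^2=r_j^2\Big(1+\frac1{8\Lambda\log\widehat R_j}\Big).
$$
Then $\widehat R_j\ge R_1(M)$. As long as $r_j\le1$, we have
$\log\widehat R_j\le j\log4+\log(1/\rho_0)$. Since the harmonic series diverges,
there is a first index $J$ with $r_J>1$. By \eqref{compare}, we can choose
$\eps=\eps(M)$ so small that $[u(\cdot,0)]_{\rho_j}\le\exp(-\widehat R_j^3)$ for
all $j<J$.

We claim that, for $j\le J$, all points of $B(y,r_j)\times[-\rho_j^2,0]$ are
$\rho_j$-quiet. This is true for $j=0$. For $j<J$, the solution
$\rho_ju(y+\rho_j\,\cdot,\rho_j^2\,\cdot)$ belongs to
$\mathcal T(M,\widehat R_j)$, and Lemma \ref{grow} takes us from $j$ to $j+1$.
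As $|y|<1<r_J$, the origin is $\rho_J$-quiet, and we take $\rho=\rho_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint}]
If \eqref{endlimsup} fails, then
$v\in L_\infty(0,T;\dot B^{-1}_{\infty,\infty})$. So it suffices to prove the
second assertion of the theorem. By scaling, we may assume that $T=2$.

We use the theorem of Seregin and Zhou \cite[Theorem 1.2]{SZ}. For
$z\in\R^3\times[1,T[$ and $r<1/2$, it bounds the three velocity terms of
$\mathcal E(z,r)$ in terms of
$\|v\|_{L_\infty(0,T;\dot B^{-1}_{\infty,\infty})}$ and
$\int_{Q(z,1)}(|v|^3+|p|^{3/2})$ only. With the pressure given by the Riesz
transforms, the latter integral is bounded uniformly in $z$ by the energy
inequality. Iteration of \eqref{pdecay} then bounds the pressure term as well.
Hence there is $M$ such that $\mathcal E(z,r)\le M$ for all
$z\in\R^3\times[1,T[$ and $r\le1/4$.

Let $3/2\le t<T$. By Leray's lower bound \cite{Le}, there is $x_0$ with
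$|v(x_0,t)|>c^{-1}(T-t)^{-1/2}$. For $r\le1/4$, the solution
$u=rv(x_0+r\,\cdot,t+r^2\,\cdot)$ belongs to $\mathcal T(M,1)$. It satisfies
$|u(0,0)|>1/\rho$ if $r\ge c\sqrt{T-t}/\rho$. By Proposition \ref{typeI},
\begin{equation}\label{allscales}
[v(\cdot,t)]_r>\eps\qquad\text{for}\quad c\rho^{-1}\sqrt{T-t}\le r\le1/4 .
\end{equation}
Together with \eqref{sum}, this proves \eqref{endrate}.

Finally, $\partial_tv\in L_{4/3}(0,T;W^{-1}_2(\R^3))$, so that
$[v(\cdot,t)-v(\cdot,T)]_r\to0$ as $t\uparrow T$ for each fixed $r$. By
\eqref{allscales}, $[v(\cdot,T)]_r\ge\eps$ for all $r\le1/4$. On the other hand,
$[f]_r\to0$ as $r\to0$ for every $f\in C_0^\infty$. By \eqref{sum} with
$q=\infty$, the distance from $v(\cdot,T)$ to $C_0^\infty$ in
$\dot B^{-1}_{\infty,\infty}$ is at least $\eps/c$.
\end{proof}

\end{document}
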